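# Alternating sign matrices in the antiferroelectric phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** Give an alternating sign matrix weight $x$ for each entry $-1$. For every $x>4$ we find the limiting distribution of such a matrix near its center: the corner sums are discrete Gaussians, and the mean entry is an infinite product. We also prove Baxter's formulas for the staggered polarization of the six-vertex model and for the magnetization jump of the planar Potts model. The argument rests on a deformation of the Izergin–Korepin determinant that records the height of the central plateau.

Choose an $n\times n$ alternating sign matrix (ASM) $(a_{ij})$ with probability proportional to $x^k$, where $k$ is the number of entries equal to $-1$. Let $C_{ij}$ be the sum of the entries in its first $i$ rows and first $j$ columns. Our main result is:

**Theorem 1.** *Let $x=2+2\cosh\lambda$ with $\lambda>0$, and let $(i,j)$ stay within a bounded distance of $(n/2,n/2)$ as $n\to\infty$. Up to $o(1)$ in total variation,*
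$$P(C_{ij}=b)\ \propto\ \exp\Big(-2\lambda\big(b-\tfrac{i+j}2+\tfrac n4\big)^2\Big),\qquad b\in\mathbb Z .$$
*The mean of $a_{ij}$ tends to $0$ for even $n$, while for odd $n$*
$$E\,a_{ij}=(-1)^{i+j+(n-1)/2}\prod_{r=1}^\infty\tanh^2\frac{r\lambda}2+o(1).$$

Kuperberg [14] evaluated the total weight for $x=1,2,3$ using the Izergin–Korepin determinant [11]. The interior of a matrix is harder to reach. For $x=1$ the limit shape [5] and the edge fluctuations [15] are now known, but Colomo and Pronko [6] describe the count with one prescribed interior entry as out of reach. The range $x>4$ is the *antiferroelectric phase*. There, Zinn-Justin [20] and Bleher and Liechty [4] found a theta function in the asymptotics of the total weight, and an ordered central region was predicted and simulated [7, 17, 20].

Theorem 1 comes from a description of the whole local limit. The *height function* of an ASM is $h(i,j)=i+j-2C_{ij}$. For each half-integer $t$, the six-vertex model with $x>4$ has a Gibbs state $\Gamma_t$, obtained from boundary heights that alternate between $t-\frac12$ and $t+\frac12$ [10].

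**Theorem 2.** *Up to $o(1)$ in total variation, the heights in a window of bounded size about the center are distributed as follows. Choose $t\in\mathbb Z+\frac12$ with probability proportional to $e^{-\lambda(t-n/2)^2}$, and then sample from $\Gamma_t$.*

The other ingredient is the exact law of one height in $\Gamma_t$. It establishes two predictions of Baxter.

**Theorem 3.** *Under $\Gamma_t$, the height at $(i,j)$ takes each value $k\equiv i+j \pmod 2$ with probability proportional to $e^{-\lambda(k-t)^2}$. The spontaneous staggered polarization, which is the mean height difference across an edge, has absolute value*
$$P_0=\prod_{r=1}^\infty\tanh^2 r\lambda .$$
*For the square-lattice Potts model with $q=4\cosh^2\lambda>4$ states, the spontaneous magnetization at the transition point is*
$$\prod_{r=1}^\infty\frac{1-y^{2r-1}}{1+y^{2r}},\qquad y=e^{-2\lambda}.$$

Baxter derived the first product in 1973 [1] and the second in 1982 [2]; see also [12]. Those derivations rely on unproved assumptions about transfer matrices, and we know of no earlier proof. It is a theorem of Duminil-Copin, Gagnebin, Harel, Manolescu and Tassion [8] that the magnetization is positive. We use their result, together with standard monotonicity properties of the random-cluster model [13]. Our methods say nothing about $x\le4$.

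### Credits

The loop expansion below is due to Baxter, Kelland and Wu [3], and it appears in Kuperberg's proof of the Yang–Baxter equation. The idea of comparing its two versions, with parameters $\lambda$ and $-\lambda$, is taken from Ray and Spinka [16] and Glazman and Peled [10]. Determinants of the shape in Theorem 6 are known from refined Cauchy identities [18, 19]; we have not seen the interpretation given here. The discrete gas of Section 2 is Zinn-Justin's [20], and the doubling argument of Section 3 is a form of reflection positivity [9].

## 1. State sums

The *sites* are the points of $\{0,\dots,n\}^2$, arranged like matrix indices, so that $(0,0)$ is the northwest (NW) corner. The height function changes by $\pm1$ along each edge. It equals $0$ at the NW and SE corners, equals $n$ at the NE and SW corners, and is linear along the sides. In particular $h(i,j)\ge|i-j|$. Every such function comes from exactly one ASM.

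Each unit square, or *cell*, corresponds to a matrix entry. At least one of its diagonals joins equal heights. If both do, the cell is a *saddle*, with an upper and a lower diagonal. The saddles are the non-zero entries, so $h$ has weight proportional to $c^{\#\text{saddles}}$, where
$$c=\sqrt x=e^{\lambda/2}+e^{-\lambda/2}.$$

A *diagram* is a choice of one diagonal in every cell. The components of the graph of chosen diagonals are its *clusters*. They are separated by disjoint curves, which consist of closed *loops* and of $2n$ *strands* with ends on the boundary.

Given $h$, we choose two diagrams $\omega^+$ and $\omega^-$ whose diagonals join equal heights. At each saddle, independently, both take the upper diagonal with probability $e^{-\lambda/2}/c$, and both take the lower diagonal with the same probability. Otherwise $\omega^+$ takes the upper diagonal and $\omega^-$ takes the lower.

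The heights on the two sides of a strand are constant. The boundary values therefore force the strands into a pattern $\pi_m$, for some $0\le m\le n$. In this pattern $m$ nested strands cut off each of the NW and SE corners, and $n-m$ cut off each of the other two. The cluster that borders the innermost strands from the inside is the *plateau*; its height is $m$. Let $m_\pm$ be the value of $m$ for $\omega^\pm$.

The *mirror symmetry* is the map $(i,j)\mapsto(i,n-j)$, $h\mapsto n-h$. It preserves the joint law, exchanges $\omega^+$ with $\omega^-$, and sends $m_\pm$ to $n-m_\mp$.

**Lemma 4 (Baxter, Kelland, Wu).** *The probability that $\omega^\pm$ is a given diagram with pattern $\pi_m$ is proportional to*
$$e^{\pm\lambda m}(2\cosh\lambda)^{\#\mathrm{loops}} .$$
*Given $\omega^\pm$, the height changes on entering the loops are independent. Each is $\mp1$ with probability $e^\lambda/(2\cosh\lambda)$, and $\pm1$ otherwise.*

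*Proof.* In the joint weight of $(h,\omega^+)$, a cell contributes $e^{\lambda D/4}$. Here $D$ is the sum of the heights on the chosen diagonal minus the sum on the other diagonal. Collect the terms belonging to each site. Up to a constant coming from the boundary, the total exponent is
$$\lambda\sum_K h(K)\big(\#\text{edges}(K)-\#\text{sites}(K)\big)=\lambda\sum_K h(K)\big(\#\text{holes}(K)-1\big),$$
where $K$ runs over the clusters. Each hole of $K$ is bounded by one loop, and each cluster that misses the boundary is directly enclosed by one loop. Thus a loop contributes $\lambda$ times the height outside minus the height inside, and a boundary cluster contributes $-\lambda h(K)$. The heights of the $2n+1$ boundary clusters add up to $n(n+1)-m$. Finally, every choice of height changes at the loops gives a valid $h$. The case of $\omega^-$ is the same. $\square$

A *path* moves along edges. An *$\omega$-path* may also use the diagonals of $\omega$, and a *king path* may use all diagonals. We will often use the following observation:

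$(*)$ A king path with $h\ge k$ becomes a path with $h\ge k-1$ if each diagonal step is replaced by two edges. The same holds for upper bounds.

Among sites with $h\ge k$, a diagonal can even be replaced without losing height, unless it is the upper diagonal of a saddle with heights $k$ and $k-1$. Call a chosen diagonal of that kind a *bridge at height $k$*.

Let $M$ be the largest $k$ such that a king path with $h\ge k$ joins the NE and SW corners. This *pass height* depends only on the ASM.

**Lemma 5.** *We have $m_\pm\ge k$ if and only if an $\omega^\pm$-path with $h\ge k$ joins the NE and SW corners. Consequently*
$$m_-\le m_+\le M\le m_-+1 .$$

*Proof.* The plateau meets all four sides. Together with parts of the boundary, it joins NE to SW at heights at least $m$, and NW to SE at heights at most $m$. Two $\omega$-paths that cross share a site, and the first claim follows. Every bridge of $\omega^-$ is a bridge of $\omega^+$, which gives $m_-\le m_+$. The last inequality is $(*)$. $\square$

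We now count diagrams according to $m$. Give row $i$ a parameter $\xi_i$ and column $j$ a parameter $\eta_j$. In cell $(i,j)$, the NW–SE diagonal and the NE–SW diagonal have the respective weights
$$\alpha_{ij}=\sinh(\lambda-\xi_i+\eta_j),\qquad \beta_{ij}=\sinh(\xi_i-\eta_j).$$
A loop has weight $2\cosh\lambda$. The pattern $\pi_m$ has weight $\kappa^m$, and every other pattern has weight $0$. Let $Z_n(\kappa)$ be the total weight of all diagrams.

**Theorem 6.** *The state sum is*
$$Z_n(\kappa)=\frac{\prod_{i,j}\alpha_{ij}\beta_{ij}}{\prod_{i<j}\sinh(\xi_i-\xi_j)\sinh(\eta_j-\eta_i)}\ \det\Big(\frac1{\beta_{ij}}+\frac\kappa{\alpha_{ij}}\Big).$$

At $\kappa=e^{\pm\lambda}$ this is the Izergin–Korepin determinant, up to simple factors.

*Proof.* View the rows as lines heading east and the columns as lines heading south. More generally, suppose that a line with parameter $\xi$ crosses a line with parameter $\eta$ that heads to its right. Give weight $\sinh(\lambda-\xi+\eta)$ to the smoothing that respects the orientations, and weight $\sinh(\xi-\eta)$ to the other one. The Yang–Baxter equation in loop form [14] allows a line to pass over the crossing of two others, when the three headings lie in a half-plane.

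Two ends on the same side are never joined in $\pi_m$. So a crossing placed against one side has only one effective smoothing, and it acts as a scalar. Insert such a crossing between two adjacent rows on the left, move it through, and remove it on the right. This shows that $Z_n$ is symmetric in the $\xi_i$. The same goes for the $\eta_j$.

Now put $\xi_1=\eta_1+\lambda$. The corner cell is forced and has weight $\sinh\lambda$. One of its arcs cuts off the NW corner. The other arc joins the first column to the first row, forming a line that heads north and then east. The weights of its crossings are those of a single line with parameter $\xi_1$. Move this line to the southeast, so that it runs along the bottom and then up the right side. Its crossings can now be removed one at a time, starting from its two ends. They give the factors $\beta_{1j}$ and $\beta_{i1}$, and leave an arc around the SE corner. The two corner arcs raise $m$ by one. Hence
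$$Z_n(\kappa)=\kappa\,\sinh\lambda\prod_{j>1}\beta_{1j}\prod_{i>1}\beta_{i1}\cdot Z_{n-1}(\kappa),$$
where $\xi_1$ and $\eta_1$ are omitted on the right.

The proposed formula obeys the same recursion. Indeed, only the term $\kappa/\alpha_{11}$ of the first row survives, and $\alpha_{1j}=\sinh(\eta_j-\eta_1)$ and $\alpha_{i1}=\sinh(\xi_1-\xi_i)$ cancel against the denominator.

Both sides also satisfy $Z_n(\kappa;\xi,\eta)=\kappa^nZ_n(1/\kappa;\lambda-\xi,-\eta)$; for the state sum this is a left–right reflection. By induction and symmetry, the two sides agree at the $2n$ points $\xi_1=\eta_j$ and $\xi_1=\eta_j+\lambda$. After multiplication by $e^{n\xi_1}$, each side is a polynomial of degree at most $n$ in $e^{2\xi_1}$. For the right side this holds because the determinant is antisymmetric, so that the denominator divides out. Thus they are equal. $\square$

## 2. Determinants

Consider the gas of $n$ particles $l_1<\dots<l_n$ on $\mathbb Z$ with probability proportional to
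$$\prod_{a<b}(l_b-l_a)^2\prod_a e^{-\lambda|l_a|}.$$

**Lemma 7.** *The plateau height $m_+$ has the same law as the number of particles in $[0,\infty)$. Moreover, $P(m_+=m_-)$ is the probability that $0$ is vacant.*

*Proof.* For $0<v<\lambda$,
$$\frac1{\sinh v}+\frac\kappa{\sinh(\lambda-v)}=2\sum_{l<0}e^{(2l+1)v}+2\kappa\sum_{l\ge0}e^{(2l+1)(v-\lambda)} .$$
Expand the determinant of Theorem 6 by the Cauchy–Binet formula, and let $\xi_i\to\lambda/2$ and $\eta_j\to0$. Then all the $\alpha_{ij}$ and $\beta_{ij}$ become equal. Up to a non-zero factor independent of $\kappa$, the limit of $Z_n(\kappa)$ is
$$\sum_{l_1<\dots<l_n}\kappa^{\#\{a:\,l_a\ge0\}}\prod_{a<b}(l_b-l_a)^2\prod_ae^{-\lambda|l_a+1/2|}.$$
By Lemma 4, the coefficients of $Z_n(e^\lambda\kappa)$ are proportional to the law of $m_+$. The extra $e^\lambda$ turns the one-particle weight into $e^{\lambda/2}e^{-\lambda|l|}$. This proves the first claim.

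The gas is symmetric under $l\mapsto-l$, so $2E\,m_+=n+P(0\text{ is occupied})$. Mirror symmetry gives $E\,m_-=n-E\,m_+$. Since $m_+-m_-$ is $0$ or $1$, the second claim follows. $\square$

**Lemma 8.** *The probability that $m_+=m_-$ is exponentially small in $n$.*

*Proof.* The gas is a determinantal process. Its kernel is the projection of $\mathcal H=\ell^2(\mathbb Z,e^{-\lambda|l|})$ onto the polynomials of degree less than $n$. The probability that $0$ is vacant is therefore the squared distance from the unit vector $\delta_0$ to these polynomials.

The function $\theta(\zeta)=\frac\lambda\pi\operatorname{artanh}\zeta$ maps the unit disk onto the strip $|\operatorname{Im}\theta|<\lambda/4$. Hence $\zeta\mapsto(e^{il\theta(\zeta)})_{l\in\mathbb Z}$ is a bounded analytic function with values in $\mathcal H$. Its $k$th Taylor coefficient is a polynomial in $l$ of degree at most $k$, and these coefficients have bounded norm. For real $|\theta|\le\pi$ we have $|\zeta|\le\rho=\tanh(\pi^2/\lambda)<1$. So $e^{il\theta}$ is within $O(\rho^n)$ of a polynomial of degree less than $n$. Averaging over $\theta\in[-\pi,\pi]$ gives the same bound for $\delta_0$. $\square$

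**Theorem 9.** *Outside an event of exponentially small probability,*
$$M=m_+=m_-+1\qquad\text{and}\qquad|M-n/2|\le n/10. \tag{1}$$
*Up to $o(1)$ in total variation, $P(M=m)$ is proportional to $e^{-\lambda(m-1/2-n/2)^2}$.*

*Proof.* The equalities follow from Lemmas 5 and 8. Let $p$ be the law of $m_+$. Reflecting a diagram preserves the number of loops, so Lemma 4 gives
$$p(m)=e^{\lambda(2m-n)}p(n-m).$$
The law of $m_-$ is $p(n-\cdot)$. Hence $p(m+1)$ and $p(n-m)$ differ by an exponentially small amount in total variation.

The first relation bounds $P(m_+\le n/2-K)$ by $e^{-2\lambda K}$, and the second transfers this bound to the upper tail. This gives (1) and tightness. Together the two relations give $p(m+1)=e^{-\lambda(2m-n)}p(m)+o(1)$, which identifies the limit. $\square$

## 3. The center

The determinant does not tell us where the plateau lies. In this section we show that the innermost strands stay away from the center.

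We first recall the infinite-volume states. Fix an integer $k$ and a simple cycle $\gamma$ of edges in $\mathbb Z^2$. In every cell outside $\gamma$, choose the diagonal whose ends have the parity of $k$. Inside $\gamma$, give a diagram the weight $(2\cosh\lambda)^{\#\text{loops}}$. This is the wired self-dual random-cluster model with $q=4\cosh^2\lambda$.

Assign height $k$ to the infinite cluster, and choose the changes at the loops as for $\omega^\pm$ in Lemma 4. Call the resulting law $\nu^\pm_{k,\gamma}$. The computation in that lemma shows that, given the heights on $\gamma$, the heights inside have weight $c^{\#\text{saddles}}$.

Wired random-cluster measures dominate their infinite-volume limit, and they converge to it as the domain grows [13]. For $q>4$, the main theorem of [8] says that in this limit the diameter of a cluster of the other parity has an exponential tail. The same bound then holds uniformly in $\gamma$. So $\nu^\pm_{k,\gamma}$ converges locally to a measure $\nu_k^\pm$, which is invariant under even translations. Glazman and Peled [10] identify $\nu_k^+$ with the state $\Gamma_{k-1/2}$.

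We also use monotonicity in the boundary values. If the four neighbors of a site have equal height, then the odds of the higher value at that site are $c^{u-d}$, where $u$ and $d$ count the diagonal neighbors at the higher and the lower value. Since $c\ge1$, the heat-bath dynamics is monotone, and higher boundary values give stochastically higher heights.

Distances will be measured in $\ell^1$, and $B(z,r)$ denotes a ball. An event is *negligible* if its probability is $O(n^{-A})$ for every $A$. Put
$$R=\lceil\log^2n\rceil,\qquad r=20R^2,\qquad s=\lceil\log^5n\rceil .$$
Let $L_{NW}$ and $L_{SE}$ be the sets of sites joined to those corners by $\omega^+$-paths with $h<m_+$. Let $H_{NE}$ and $H_{SW}$ be the sets joined to those corners by $\omega^-$-paths with $h>m_-$. Mirror symmetry exchanges the two pairs.

**Lemma 10.** *Outside a negligible event, no site at distance more than $n/20$ from the boundary is within distance $s$ of both $L_{NW}$ and $L_{SE}$. The same holds for $H_{NE}$ and $H_{SW}$.*

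*Proof.* By symmetry it is enough to treat the first pair. We may assume (1). Given $\omega^+$, the heights of the nested clusters around a site form a random walk with downward drift. The chance that it ever rises by $s$ above an earlier value is at most $ne^{-2\lambda s}$. So we may also assume that every site $u$ is joined to the boundary by an $\omega^+$-path with $h\ge h(u)-s$.

Suppose that $z$ is within $s$ of both sets. We will change the configuration near $z$ so that $m_+=m_-$.

Put $k=m_+-1$, $B=B(z,s)$ and $d(u)=|u-z|$. Call a site *high* if $h>k$. A *high path* is a path of high sites that may use edges and the bridges of $\omega^+$ at height $k+1$. No high path avoiding $B$ joins the NE and SW corners, because $L_{NW}\cup B\cup L_{SE}$ is in the way. So a high site outside $B$ is joined to at most one of these corners by a high path avoiding $B$. We call that corner its *type*.

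Let $N$ be the set of sites joined to the NE or SW corner by a high path that avoids $B$ and uses no bridges. We have $h\le k+2s$ on $B$. By our second assumption and $(*)$, every site with $h\ge k+3s+2$ lies in $N$.

Choose $T\in\{5s,5s+1\}$ so that the sites with $d=T$ have the parity of $k$. Consider the annulus $s<d\le2T-s$, and split its high sites into components under high paths within the annulus. Call a component *strong* if it meets $N$, and *weak* otherwise. On the weak components, replace $h$ by
$$h'=\min\big(h,\ k+|d-T|\big).$$
Since $h\le k+3s+1$ there, nothing changes on the rims of the annulus. Nothing changes at sites of height $k+1$ either. So $h'$ is a height function.

In every cell that meets $B^*=B(z,2T-s)$, let the two new diagrams agree. They take the lower diagonal if the cell is a saddle of $h'$ with a corner in a weak component. Otherwise they follow $\omega^+$, or take the forced diagonal. No new high paths are created. No high path crosses the annulus through a weak component, while $N$ and the strong components are intact.

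We claim that the new values satisfy $m'_+=m'_-$. The set $\{h\ge k\}$ has not changed, so $m_-'\ge k$ by $(*)$. Also $m'_+\le M=k+1$. It remains to show that $m'_+=k+1$ implies $m_-'\ge k+1$.

Follow a new high path from NE to SW, and take its last site of type NE outside $B^*$. The path then makes an excursion into $B^*$, which must visit $B$. So the excursion begins and ends in strong components. The first has type NE, and by our choice the last has type SW. Each is joined to its corner through $N$, without bridges. Inside $B^*$ the two new diagrams agree. Hence the new $\omega^-$ also joins NE to SW through high sites, which proves the claim.

The change affects $O(s^2)$ cells. It alters probabilities by a factor $e^{O(s^2)}$, and for given $z$ it is at most $e^{O(s^2)}$-to-one. Lemma 8 finishes the proof. $\square$

Let $\Delta=\{i+j=n\}$ be the diagonal from NE to SW. Let $\Delta^\circ$ be the part of it with $|i-j|\le3n/4$. For $z\in\Delta^\circ$ and an integer $k$, define
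$$S_k(z)=\sum_{a=1}^R\operatorname{sign}\big(h(u_a)-k\big),\qquad u_a=z+a(5R,-5R).$$
This statistic depends only on the heights on $\Delta$.

**Lemma 11.** *Outside a negligible event, the following holds for all $z\in\Delta^\circ$ and all $k$. If a cycle with $h\ge k$ surrounds $B(z,r)$, then $S_k(z)>0$. If a cycle with $h\le k$ surrounds it, then $S_k(z)<0$.*

*Proof.* We prove the first statement; the second is the same with $\nu^+$ in place of $\nu^-$. Condition on the outermost such cycle $\gamma$ and on the heights on and outside it. Under $\nu^-_{k,\gamma}$, the heights on $\gamma$ are $k$ or $k\pm1$ according to parity, so they are no larger than ours. Since $S_k(z)$ is increasing in $h$, it suffices to bound $\nu^-_{k,\gamma}(S_k(z)\le0)$.

Under this measure, outside a negligible event, no cluster of the other parity has diameter $R$ or more. Then each $B(u_a,R/2)$ is surrounded, within $B(u_a,2R)$, by a circuit of diagonals from the infinite cluster. Given the outermost such circuits and their exterior, the $h(u_a)$ are independent, with laws close to their laws under $\nu^-_k$. Under $\nu_k^-$ the steps are biased upward, so $\operatorname{sign}(h(u_a)-k)$ has a fixed positive mean. Hoeffding's inequality bounds the remaining probability by $e^{-\Omega(R)}$. $\square$

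The diagonal $\Delta$ cuts the square into two halves, which are exchanged by a reflection $\vartheta$ that preserves the weights. A cell bisected by $\Delta$ has weight $1+(c-1)\mathbf 1_{\text{saddle}}$. If it is a saddle, mark it with probability $1-1/c$, and if it is marked, record the common height of its two corners off $\Delta$. Given the heights on $\Delta$, the marks and the records, the two halves are independent reflected copies of one another. This includes the diagonals in the cells that are not bisected. Thus, if an event $E$ depends on one half and an event $F$ depends on the heights on $\Delta$, the Cauchy–Schwarz inequality gives
$$P(E\cap F)^2\le P(E\cap\vartheta E\cap F). \tag{2}$$

**Lemma 12.** *Outside a negligible event, $L_{NW}$ and $L_{SE}$ do not come within distance $s/2$ of $\Delta$.*

*Proof.* We discard negligible events without comment, including the exceptions to (1) and to Lemmas 10 and 11. All union bounds have polynomially many terms.

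*Step 1. With $k=m_+-1$, we have $S_k(z)>0$ for every $z\in\Delta^\circ$.*

Some path with $h\ge k$ joins NE to SW while avoiding $B(z,r)$. Otherwise, by planar duality, a king path in $B(z,r)\cup\{h<k\}$ would join the top or left side to the bottom or right side. By $(*)$, the sets $L_{NW}$ and $L_{SE}$ would then coincide or would both come within $r+2$ of $z$. This contradicts Lemma 5 or Lemma 10.

The path has two consecutive visits $a,b$ to $\Delta$ on opposite sides of $z$, and between them it stays in one half. Fix $z,k,a,b$ and the half. Let $E$ be the event that this half contains a path from $a$ to $b$ with $h\ge k$ that avoids $B(z,r)$. On $E\cap\vartheta E$, a cycle with $h\ge k$ surrounds the ball. By Lemma 11 and (2), the event $E\cap\{S_k(z)\le0\}$ is negligible. Step 1 follows.

*Step 2. Some $z\in\Delta^\circ$ is surrounded, together with $B(z,r)$, by a cycle with $h\le m_+$.*

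Since $h\ge|i-j|$, the two ends of $\Delta^\circ$ lie in $H_{NE}$ and $H_{SW}$. By Lemma 10, some $z\in\Delta^\circ$ is at distance more than $s/2$ from both sets. Suppose that there were no such cycle around this $z$. Then a king path with $h>m_+$ would lead from $B(z,r+2)$ to the boundary. By $(*)$ it would lie in $H_{NE}$ or $H_{SW}$, a contradiction.

*Step 3.* Fix $k$ and a site $v$ with $i+j<n$ within $s/2$ of $\Delta$. Let $E$ be the event that an $\omega^+$-path with $h\le k$ joins the NW corner to $v$ within $\{i+j<n\}$. Suppose that $E\cap\vartheta E$ occurs.

If $m_+>k$, then $v\in L_{NW}$ and $\vartheta v\in L_{SE}$. Both are within $s/2$ of one site of $\Delta$, which lies in $\Delta^\circ$ because $h(v)\le 3n/5$. This contradicts Lemma 10. So $m_+\le k$. By Step 2 and Lemma 11, $S_k(z)<0$ for some $z\in\Delta^\circ$.

By (2), it is therefore negligible that $E$ occurs while $S_k(z)>0$ for all $z\in\Delta^\circ$. Now if $L_{NW}$ comes within $s/2$ of $\Delta$, then $E$ occurs for $k=m_+-1$ and some $v$. Step 1 shows that this is negligible. The same argument applies to $L_{SE}$. $\square$

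*Proof of Theorem 2.* By Lemma 12 and mirror symmetry, $L_{NW}$ and $L_{SE}$ stay away from $\Delta$, while $H_{NE}$ and $H_{SW}$ stay away from the other diagonal. Consider a boundary cluster of $\omega^+$ other than the plateau. If it is lower than the plateau, it lies in $L_{NW}$ or $L_{SE}$. If it is higher, then by $(*)$ and (1) it lies in $H_{NE}$ or $H_{SW}$. Hence, with probability $1-o(1)$, a ball of radius $s/3$ about the center lies on the inner side of all the strands.

Condition on the strands of $\omega^+$. By Lemma 4, the diagram on their inner side is a wired random-cluster sample, whose boundary cluster has height $m_+$. So the heights near the center converge to $\nu^+_{m_+}=\Gamma_{m_+-1/2}$. Theorem 9 gives the law of $t=m_+-\frac12$. $\square$

We have shown that, given $M=k$, the local limit is $\nu_k^+$. The mirror-image argument uses $\omega^-$, whose plateau has height $M-1$, and shows that the same limit is $\nu_{k-1}^-$. Each fixed value of $M-\lfloor n/2\rfloor$ has probability bounded below, so
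$$\nu_k^+=\nu_{k-1}^-. \tag{3}$$
This identity was first proved, in a different way, in [10].

## 4. Products

*Proof of Theorem 3.* By translation we may take $t=-\frac12$, so that the state is $\nu_0^+$. Let $p(k)$ be the probability that a site with the parity of $k$ has height $k$.

Given the number $N$ of loops around the site, its height is a sum of $N$ independent steps, and a down step is $e^{2\lambda}$ times as likely as an up step. Therefore
$$p(k)=e^{-2\lambda k}p(-k).$$
The map $h(i,j)\mapsto-1-h(i+1,j)$ carries $\nu_0^+$ to $\nu_{-1}^-$. By (3) it preserves $\nu_0^+$, so
$$p(k)=p(-1-k).$$
Composing these two reflections gives $p(k+1)=e^{-2\lambda(k+1)}p(k)$. Since $p$ sums to $1$ over each parity class,
$$p(k)=\frac{y^{k(k+1)/2}}{\Sigma},\qquad \Sigma=\sum_{k\ge0}y^{k(k+1)/2}=\prod_{r\ge1}\frac{1-y^{2r}}{1-y^{2r-1}}=\prod_{r\ge1}(1-y^r)(1+y^r)^2 .$$
This is the stated law.

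The mean height at an even site exceeds the mean height at an odd site by
$$\sum_k(-1)^kk\,p(k)=\frac1\Sigma\sum_{k\ge0}(-1)^k(2k+1)y^{k(k+1)/2}=\frac1\Sigma\prod_{r\ge1}(1-y^r)^3=\prod_{r\ge1}\Big(\frac{1-y^r}{1+y^r}\Big)^2,$$
by Jacobi's identity. This is $P_0$.

The Potts magnetization is the probability that a vertex belongs to the infinite cluster of the wired measure [13]. For an even site, this is $P(N=0)$. A single step $X$ satisfies $E(ie^\lambda)^X=0$, and $E\,e^{\lambda h}\le1$. Therefore
$$P(N=0)=E\,(ie^\lambda)^h=\frac1\Sigma\sum_{r\in\mathbb Z}(-1)^ry^{2r^2}=\frac1\Sigma\prod_{r\ge1}\frac{1-y^{2r}}{1+y^{2r}}=\prod_{r\ge1}\frac{1-y^{2r-1}}{1+y^{2r}}.\qquad\square$$

*Proof of Theorem 1.* The normalization $\Sigma$ depends neither on $t$ nor on the parity of the site. By Theorems 2 and 3, the limiting probability that $h(i,j)=k$ is proportional to
$$\sum_te^{-\lambda(t-n/2)^2-\lambda(k-t)^2}=e^{-\lambda(k-n/2)^2/2}\sum_te^{-2\lambda(t-k/2-n/4)^2}.$$
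The last sum runs over $\mathbb Z+\frac12$, so it does not change when $k$ changes by $2$. Substituting $k=i+j-2b$ gives the law of $C_{ij}$.

The entry itself is
$$a_{ij}=\tfrac12\big(h(i-1,j)+h(i,j-1)-h(i,j)-h(i-1,j-1)\big).$$
Under $\Gamma_{m-1/2}$ its mean is $-(-1)^{i+j+m}P_0$. It remains to average $(-1)^m$ using Theorem 9. For even $n$, the symmetry $m\mapsto n+1-m$ reverses parity, and the average tends to $0$. For odd $n$, the average is, up to $o(1)$,
$$(-1)^{(n+1)/2}\,\frac{\sum_r(-1)^re^{-\lambda r^2}}{\sum_re^{-\lambda r^2}}=(-1)^{(n+1)/2}\prod_{r\ge1}\tanh^2\frac{(2r-1)\lambda}2,$$
by the triple product formula. This supplies the odd-numbered factors of the product in Theorem 1, and $P_0$ supplies the even-numbered ones. $\square$

## References

1. R. J. Baxter, Spontaneous staggered polarization of the F-model, *J. Stat. Phys.* 9 (1973).
2. R. J. Baxter, Magnetisation discontinuity of the two-dimensional Potts model, *J. Phys. A* 15 (1982).
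3. R. J. Baxter, S. B. Kelland and F. Y. Wu, Equivalence of the Potts model or Whitney polynomial with an ice-type model, *J. Phys. A* 9 (1976).
4. P. Bleher and K. Liechty, Exact solution of the six-vertex model with domain wall boundary conditions: antiferroelectric phase, *Comm. Pure Appl. Math.* 63 (2010).
5. A. Bufetov and E. Obukhov, The limit shape of uniform alternating sign matrices, arXiv:2612.02173.
6. F. Colomo and A. G. Pronko, Frozen-corner enumeration of alternating sign matrices, arXiv:2509.14006.
7. F. Colomo, A. G. Pronko and P. Zinn-Justin, The arctic curve of the domain wall six-vertex model in its antiferroelectric regime, *J. Stat. Mech.* (2010).
8. H. Duminil-Copin, M. Gagnebin, M. Harel, I. Manolescu and V. Tassion, Discontinuity of the phase transition for the planar random-cluster and Potts models with $q>4$, *Ann. Sci. Éc. Norm. Supér.* 54 (2021).
9. J. Fröhlich, R. Israel, E. H. Lieb and B. Simon, Phase transitions and reflection positivity I, *Comm. Math. Phys.* 62 (1978).
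10. A. Glazman and R. Peled, On the transition between the disordered and antiferroelectric phases of the 6-vertex model, *Electron. J. Probab.* 28 (2023).
11. A. G. Izergin, Partition function of the six-vertex model in a finite volume, *Soviet Phys. Dokl.* 32 (1987).
12. A. G. Izergin, N. Kitanine, J. M. Maillet and V. Terras, Spontaneous magnetization of the XXZ Heisenberg spin-1/2 chain, *Nuclear Phys. B* 554 (1999).
13. G. Grimmett, *The Random-Cluster Model*, Springer, 2006.
14. G. Kuperberg, Another proof of the alternating sign matrix conjecture, *Internat. Math. Res. Notices* (1996).
15. Y. Liao, The Airy line ensemble at the edge of uniform alternating sign matrices, arXiv:2609.20603.
16. G. Ray and Y. Spinka, A short proof of the discontinuity of phase transition in the planar random-cluster model with $q>4$, *Comm. Math. Phys.* 378 (2020).
17. O. F. Syljuåsen and M. B. Zvonarev, Directed-loop Monte Carlo simulations of vertex models, *Phys. Rev. E* 70 (2004).
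18. S. O. Warnaar, Bisymmetric functions, Macdonald polynomials and $\mathfrak{sl}_3$ basic hypergeometric series, *Compos. Math.* 144 (2008).
19. M. Wheeler and P. Zinn-Justin, Refined Cauchy/Littlewood identities and six-vertex model partition functions III, *Adv. Math.* 299 (2016).
20. P. Zinn-Justin, Six-vertex model with domain wall boundary conditions and one-matrix model, *Phys. Rev. E* 62 (2000).
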